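\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\graf}{\mathsf{\Gamma}}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Stable homology of configuration spaces of complexes]{Stable homology of configuration spaces of graphs and simplicial complexes}
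\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the scanning theorem of McDuff and Segal, with its integral stable range, from manifolds to arbitrary finite simplicial complexes. For a graph, we identify the stable braid group with an explicit normal subgroup of a product of free groups, answering a question of An, Drummond-Cole, and Knudsen.
\end{abstract}

\maketitle

\section{Introduction}

The unordered configuration spaces
\[B_k(X)=\{c\subseteq X: |c|=k\},\qquad B(X)=\bigsqcup_{k\geq0}B_k(X)\]
of a connected manifold are well understood for large $k$. By theorems of McDuff and Segal \cite{Segal73,McDuff,Segal79}, a map called \emph{scanning} identifies their integral homology, in degrees at most $k/2$, with that of a space of sections of a sphere bundle.

Singular spaces can behave very differently. For a graph, the Betti numbers are eventually polynomial in $k$, usually of positive degree \cite{ADK20}. After finding the leading terms of these polynomials, An, Drummond-Cole, and Knudsen asked what the stable homology represents, and whether scanning or group completion has a counterpart for graphs \cite[Question 1.3]{ADK22}. We answer this question for all finite simplicial complexes.

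Let $X$ be such a complex. For a closed simplex $\sigma$, write $T_\sigma$ for the one-point compactification of the open star $\st(\sigma)$. If $\sigma\subseteq\tau$, there is a collapse map $T_\sigma\to T_\tau$. A \emph{section} is a family of maps $f_\sigma:\sigma\to T_\sigma$ such that $f_\tau|_\sigma$ is the collapse of $f_\sigma$ whenever $\sigma\subseteq \tau$. Sections form a space $\Sect(X)$, the homotopy limit of a finite diagram of finite complexes. The scanning map $s:B(X)\to \Sect(X)$ magnifies a configuration around each point:
\begin{equation}\label{eq:scan}
s(c)_\sigma(x)=\begin{cases}
x+(q-x)/\epsilon&\text{if this point lies in $\st(\sigma)$ for some $q\in c$,}\\
\infty&\text{otherwise.}
\end{cases}
\end{equation}
Here $\epsilon$ is small compared with the distances between particles.

A \emph{node} of $X$ is a vertex with disconnected link, and a \emph{block} is a component of the complement of the nodes. We write $E$ for the set of blocks; in a graph, these are the edges. A section \emph{occupies} the node $z$ if $f_z(z)=z$. It has \emph{degree} $n\in\N^E$ if it can be deformed, without changing the set of occupied nodes, to the scan of a configuration with $n_b$ particles in each block $b$. We will see that the sections occupying a given set of nodes have components indexed by $\Z^E$, and that each $n\in \N^E$ is the degree of exactly one of them. For $m\in\N^E$, write $\Sect^{\geq m}(X)$ for the space of sections of degree at least $m$, and $B^{\geq m}(X)$ for the space of configurations with at least $m_b$ particles in each block $b$.

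\begin{theorem}\label{thm:main}
Let $X$ be a finite connected simplicial complex of positive dimension, and fix $m\in \N^E$. The scanning map
\[s:B^{\geq m}(X)\to\Sect^{\geq m}(X)\]
induces an isomorphism on $H_i(-;\Z)$ provided $2i\leq m_b$ for every block $b$ of dimension at least $2$. If $X$ is a graph, then this map is a weak homotopy equivalence.
\end{theorem}

The complex may have any singularities, need not be pure, and need not have a boundary from which to add particles. The restriction to degree at least $m$ cannot be dropped: for the cone on three points, every component of $\Sect(X)$ has infinitely generated first homology.

We next describe what happens at the two extremes, where there is a single block or where every block is an edge.

\subsection{Homological stability}
For a finite set $P\subseteq X$, write $\Sect(X,P)$ for the space of sections with value $\infty$ at each point of $P$. Call $Y=X\setminus P$ \emph{irreducible} if it is connected and remains so after the removal of any finite set. Compact connected triangulated manifolds of dimension at least $2$ are of this form. So are products of two connected complexes of positive dimension, and irreducible complex varieties of positive dimension, however singular. For these spaces, the classical theorems hold without change.

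\begin{theorem}\label{thm:irreducible}
Let $P$ be a possibly empty set of vertices such that $Y=X\setminus P$ is irreducible. The components of $\Sect(X,P)$ are indexed by $\Z$, and scanning induces an isomorphism
\[H_i(B_k(Y);\Z)\cong H_i(\Sect_k(X,P);\Z)\qquad\text{for } 2i\leq k.\]
\end{theorem}

\begin{theorem}\label{thm:stability}
Let $P\subseteq X$ be a nonempty finite set such that $Y=X\setminus P$ is irreducible. Adding a particle near a point of $P$ induces an isomorphism $H_i(B_k(Y);\Z)\cong H_i(B_{k+1}(Y);\Z)$ for $2i\leq k$.
\end{theorem}

This range does not depend on the singularities, and it is optimal already for the plane. Our methods do not settle the following refinement, which is known for manifolds \cite{MillerPalmer}.

\begin{question}
For $Y$ irreducible and noncompact, is the scanning map acyclic in the limit $k\to\infty$?
\end{question}

\subsection{Stable graph braid groups}
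Let $\graf$ be a connected graph with at least one edge. Each $e\in E$ determines an \emph{edge stabilization} map $B_k(\graf)\to B_{k+1}(\graf)$, so that $H_*(B(\graf))$ is a module over the polynomial ring $\Z[E]$ \cite{ADK20}. Write $B(\graf)[E^{-1}]$ for the mapping telescope of the composite of all the edge stabilizations.

For a vertex $v$ of valence $d(v)$, the space $T_v$ consists of $d(v)$ arcs from $v$ to $\infty$, so $F_v=\pi_1(T_v)$ is free of rank $d(v)-1$. Count with sign the passages of a loop through each arc, and credit them to the corresponding edge of $\graf$. This defines a homomorphism $F_v\to\Z^E$, and we set
\[G_\graf=\ker\Big(\prod_{v}F_v\to\Z^E\Big).\]
This group is unchanged by subdivision.

\begin{theorem}\label{thm:graphs}
Scanning induces a weak homotopy equivalence
\[B(\graf)[E^{-1}]\simeq\Sect(\graf)\simeq\Z\times K(G_\graf,1).\]
In particular, the direct limit of the graph braid groups of $\graf$ under edge stabilization is $G_\graf$, and each weight of $H_*(B(\graf))[E^{-1}]$ is isomorphic to $H_*(G_\graf)$.
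\end{theorem}

Thus, group completion applies to graphs, and no plus construction is needed. For a star, $G_\graf$ is the commutator subgroup of a free group. For a theta graph, it is the fiber product of two copies of a free group over their abelianization. Passing to the stable group may lose braids, but it loses no homology.

\begin{corollary}\label{cor:injective}
The map $H_*(B_k(\graf);\Z)\to H_*(G_\graf;\Z)$ is injective for every $k$. The map $\pi_1(B_k(\graf))\to G_\graf$ is not injective in general.
\end{corollary}

For example, the torsion of every finite order found by An \cite{An} survives in the homology of these subgroups of products of free groups. Remark \ref{rem:formula} locates the terms of the asymptotic formula of \cite{ADK22} in this picture.

\subsection{Idea of proof}
The classical argument views a manifold as a union of disks, all alike. In a complex, the local models vary, and their configuration spaces are no easier than the global one. We therefore move the whole difficulty to the nonsingular part. If particles may vanish in a ball at the center of each maximal simplex, then scanning is an equivalence, whatever the singularities (Lemma \ref{lem:flexible}). Combined with McDuff's theorem for punctured balls, this gives a group completion theorem for a complex punctured in every maximal simplex (Proposition \ref{prop:completion}).

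The punctures must then be filled, and this requires Theorem \ref{thm:stability}. With Poincar\'e duality unavailable, we derive stability from a connectivity estimate for ordered configuration spaces (Lemma \ref{lem:degree}). Filling the punctures gives Theorem \ref{thm:irreducible}, and filling the nodes gives Theorem \ref{thm:main}.

\subsection{Relation to previous work}
The use of quasifibrations and of punctures follows McDuff \cite{McDuff} and B\"odigheimer \cite{Bodigheimer}. Ayala--Francis--Tanaka \cite{AFT} prove nonabelian Poincar\'e duality for stratified spaces under connectivity hypotheses on the coefficients. That theorem does not cover unlabeled configurations, for which group completion is required.

Tosteson \cite{Tosteson} proved representation stability over a field for spaces without local cut points, with no explicit range in general; see also \cite{Petersen}. The proof of Lemma \ref{lem:degree} is a quantitative, integral form of his argument, written using the graph complex of \cite{BenderskyGitler}. Braid groups of complexes and their abelianizations are studied in \cite{AnPark}.

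For graphs, the equivalence in Theorem \ref{thm:main} may be viewed as a reinterpretation of \'{S}wi\k{a}tkowski's cube complex \cite{Swiatkowski}. Maps recording the motion of particles near a vertex have been used before to detect homology classes and braids \cite{CL,Knudsen}.

\subsection{Conventions}
Homology has integer coefficients, and $0\in\N$. A map is \emph{$r$-bijective} if it induces an isomorphism on $H_i$ for all $i\leq r$. Spaces are compactly generated. Complexes are finite and have no isolated vertices. They are embedded in Euclidean space by their barycentric coordinates $t_v$ and carry the $\ell^1$ metric, in which their diameter is at most $2$. If $\sigma$ is the smallest simplex containing $x$, we write $\st(x)=\st(\sigma)$, $T_x=T_\sigma$, and $f(x)=f_\sigma(x)$.

\section{Preliminaries}

This section fixes our models for stabilization and scanning. Its main point is Lemma \ref{lem:local}, which describes scanning near the configurations that occupy given points.

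\subsection{Stars and blocks}\label{section:stars}
If $\sigma$ has dimension $j$ and link $L_\sigma$, then $\st(\sigma)$ is the product of $\R^j$ with the open cone on $L_\sigma$. Hence $T_\sigma\cong S^j\wedge\Sigma L_\sigma$, where $\Sigma$ is the unreduced suspension and $\Sigma\varnothing=S^0$. It follows that $T_\sigma$ is connected, and that $H_1(T_\sigma)=0$ unless $\sigma$ is a node or a maximal edge. Radial expansion contracts $T_x\setminus\{x\}$ to $\infty$.

An endpoint of a maximal edge is either a node or a vertex of no other edge. Therefore, a block is either an interval, or else has dimension at least $2$ everywhere and has no local cut points. In the latter case it is irreducible. An irreducible space contains no maximal edge and stays irreducible when finitely many points are removed.

\subsection{Stabilization}
Let $Y=X\setminus P$, and choose a ray in $X$ issuing from a point $p\in P$. Pushing configurations radially away from $p$ and adding a particle on the vacated part of the ray defines a \emph{stabilization} $e:B_k(Y)\to B_{k+1}(Y)$ at $p$. Up to homotopy, one may instead leave the configuration in place and add a particle on the ray closer to $p$ than all the others.

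\begin{lemma}\label{lem:injective}
Every stabilization is injective on homology.
\end{lemma}
\begin{proof}
The classical argument applies. Let $\tau_{k,j}:H_*(B_k(Y))\to H_*(B_j(Y))$ be the transfer that sums over the $j$-element subsets of a configuration. Sorting subsets by whether they contain the new particle gives $\tau_{k+1,j}\,e=\tau_{k,j}+e\,\tau_{k,j-1}$. Since $\tau_{k,k}$ is the identity, these relations force $e$ to be split injective \cite[Lem. 2.2]{Dold}.
\end{proof}

\subsection{Sections and scanning}
Sections are built one simplex at a time, in order of increasing dimension, by extending a map from the boundary. Since each $T_\sigma$ is a compact ANR, $\Sect(X,P)$ is locally path connected. Since the inclusion of the boundary and finitely many interior points into a simplex is a cofibration, we also have the following.

\begin{lemma}\label{lem:evaluation}
If $Z$ is a finite set disjoint from $P$, then evaluation $\Sect(X,P)\to\prod_{z\in Z}T_z$ is a fibration with fiber $\Sect(X,P\cup Z)$.
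\end{lemma}

Let $\widetilde B(Y)$ be the space of pairs $(c,\epsilon)\in B(Y)\times(0,\frac14)$ such that each particle is at distance greater than $2\epsilon$ from the other particles and from $P$. The projection to $B(Y)$ is a homotopy equivalence, which we often suppress. For $x\in\sigma$ and $0<\epsilon\leq 1$, set
\[\phi_{x,\epsilon}:\st(\sigma)\to\st(\sigma),\qquad \phi_{x,\epsilon}(y)=(1-\epsilon)x+\epsilon y.\]
This is a continuous family of open embeddings, the image being defined by the inequalities $t_v>(1-\epsilon)t_v(x)$ for $v\in\sigma$. We call the image a \emph{window} at $x$. It has diameter at most $2\epsilon$ and lies within $2\epsilon$ of $x$. Thus, the formula $s(c,\epsilon)_\sigma(x)=\phi_{x,\epsilon}^{-1}(c)$, with the empty set read as $\infty$, defines a map $s:\widetilde B(Y)\to\Sect(X,P)$. This is the map \eqref{eq:scan}. Note that $s(c,\epsilon)(x)=x$ if and only if $x\in c$.

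\subsection{Occupied points}
Let $Z\subseteq Y$ be either a single point or a set of vertices. For $W\subseteq Z$, put $\St_W=\prod_{w\in W}\st(w)$, and consider the open set
\[\cN_W=\{f\in\Sect(X,P): f(w)\neq\infty\text{ for }w\in W,\ f(z)\neq z\text{ for }z\in Z\setminus W\}.\]
Evaluation maps $\cN_W$ to $\St_W$. We call $(w)_{w\in W}$ the \emph{apex} of $\St_W$.

\begin{lemma}\label{lem:local}
Up to fiberwise homotopy equivalence over $\St_W$, the scanning map $s^{-1}(\cN_W)\to\cN_W$ is
\[\mathrm{id}\times(s\circ e_W):\St_W\times B(Y\setminus Z)\to\St_W\times\Sect(X,P\cup Z),\]
where $e_W$ is the composite of one stabilization at each point of $W$.
\end{lemma}
\begin{proof}
A point of $s^{-1}(\cN_W)$ has the form $(c\cup\{\phi_{w,\epsilon}(y_w)\}_{w\in W},\epsilon)$ for unique $y\in\St_W$ and $c\in B(Y\setminus Z)$. This identifies $s^{-1}(\cN_W)$ with an open subset of $\St_W\times B(Y\setminus Z)\times(0,\frac14)$. For fixed $(y,c)$, the admissible values of $\epsilon$ form an interval with left endpoint $0$. Indeed, all small values are admissible, decreasing $\epsilon$ by $\delta$ moves each new particle by at most $2\delta$, and two new particles are always more than $1$ apart. By a partition of unity, forgetting $\epsilon$ is a fiberwise homotopy equivalence.

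By Lemma \ref{lem:evaluation}, $\cN_W\to\St_W$ is a fibration. Its base is contractible, so it suffices to identify the map on the fiber over one point $y$, which we choose with $y_w\neq w$ for all $w$. This fiber and $\Sect(X,P\cup Z)$ both include into $\cN_\varnothing$ by homotopy equivalences, since each $T_z\setminus\{z\}$ is contractible. Likewise, $\widetilde B(Y\setminus Z)$ includes into $s^{-1}(\cN_\varnothing)$ by a homotopy equivalence. Finally, the map from the fiber $B(Y\setminus Z)$ to $s^{-1}(\cN_\varnothing)$ adds a particle close to each $w$ on the ray toward $y_w$, so it is $e_W$ up to homotopy.
\end{proof}

\begin{corollary}\label{cor:excision}
If $N$ is a small closed cone neighborhood of $z\in Y$, then adjoining a particle gives a homology isomorphism
\[(N,\partial N)\times B_{k-1}(Y\setminus N)\to (B_k(Y),B_k(Y\setminus\{z\})).\]
\end{corollary}
\begin{proof}
Take $W=Z=\{z\}$. By excision and the first paragraph of the preceding proof, the claim holds for the map $(y,c)\mapsto c\cup\{\phi_{z,\epsilon}(y)\}$, where $\epsilon=\epsilon(y,c)$ is small. Now increase $\epsilon$ to $1$.
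\end{proof}

\section{Filling in points}

Here we deduce the remaining results of the introduction from Theorem \ref{thm:stability} and the following proposition. These two inputs are proved, independently of this section, in Sections \ref{section:stability} and \ref{section:completion}.

\begin{proposition}\label{prop:completion}
Suppose that every maximal simplex of $X$ has dimension at least $2$, and that $P$ consists of the barycenters of all the maximal simplices together with some vertices. Let $e$ be the composite of one stabilization at each of these barycenters. Then $s:B(X\setminus P)\to\Sect(X,P)$ extends, up to homotopy, to a homology equivalence on the mapping telescope of $e$.
\end{proposition}

\subsection{Punctures}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}]
First enlarge $P$ by the barycenters of all the maximal simplices. By Theorem \ref{thm:stability}, the telescope of Proposition \ref{prop:completion} has components indexed by $\Z$, and $B_k(X\setminus P)$ includes into the $k$th of them by a $k/2$-bijective map. The conclusion therefore holds for the enlarged set.

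We remove the barycenters from $P$ one at a time. Changing notation, assume the conclusion for $P\cup\{p\}$, where $p$ is the barycenter of a maximal simplex of dimension $n\geq2$, and let $Y=X\setminus P$. Since $T_p\cong S^n$ is simply connected, Lemma \ref{lem:evaluation} identifies the components of $\Sect(X,P)$ with those of $\Sect(X,P\cup\{p\})$. The case $k=0$ is now trivial, so let $k\geq1$.

Apply Lemma \ref{lem:local} with $Z=\{p\}$. The case $W=\varnothing$ shows that
\[B_k(Y\setminus\{p\})\to\Sect_k(X,P)\cap\cN_\varnothing\]
is $k/2$-bijective. The case $W=\{p\}$ and excision identify the map
\[H_i(B_k(Y),B_k(Y\setminus\{p\}))\to H_i(\Sect_k(X,P),\Sect_k(X,P)\cap\cN_\varnothing)\]
with the map
\[s\circ e_{\{p\}}:H_{i-n}(B_{k-1}(Y\setminus\{p\}))\to H_{i-n}(\Sect_k(X,P\cup\{p\})).\]
By Theorem \ref{thm:stability} and our assumption, the latter is an isomorphism for $2(i-n)\leq k-1$, and in particular for $i\leq k/2+1$. The five lemma completes the step.
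\end{proof}

\subsection{Nodes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the set of nodes, and let $r$ be the minimum of $m_b/2$ over the blocks of dimension at least $2$. Writing $\bar b$ for the closure of $b$, we have decompositions
\[B(X\setminus Z)=\prod_{b\in E}B(b),\qquad\Sect(X,Z)=\prod_{b\in E}\Sect(\bar b,Z\cap\bar b),\]
which scanning respects up to homotopy. If $b$ is an interval, its scanning map is equivalent to the inclusion $\N\to\Z\simeq\Omega S^1$. Otherwise, Theorems \ref{thm:irreducible} and \ref{thm:stability} apply to $b$. For $n\in\N^E$, put $B_n=\prod_bB_{n_b}(b)$. The K\"unneth theorem gives the following for every $W\subseteq Z$.

\begin{itemize}
\item[$(*)$] The map $s\circ e_W$ sends the connected spaces $B_n$ into distinct components of $\Sect(X,Z)$. For $n\geq m$, the map from $B_n$ to its component is $r$-bijective, and it is a weak equivalence if $X$ is a graph.
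\end{itemize}

The sections occupying exactly the nodes of $W$ form the fiber of $\cN_W$ over the apex. Thus, Lemma \ref{lem:local} and $(*)$ justify the assertions about degree made in the introduction. In particular, $s^{-1}(\Sect^{\geq m}(X))=B^{\geq m}(X)$.

Let $\cU_W\subseteq\cN_W$ be the union of the components corresponding to the $B_n$ with $n\geq m$. It is open, and its fiber over the apex consists of the sections in $\Sect^{\geq m}(X)$ occupying exactly $W$. Moreover, $\cU_W\subseteq\Sect^{\geq m}(X)$. Indeed, the set of occupied nodes is constant on each fiber of $\cU_W\to\St_W$, and each component of such a fiber contains the scan of a configuration obtained by adding particles to a member of some $B_n$ with $n\geq m$.

List the subsets of $Z$ as $W_0=\varnothing,W_1,W_2,\ldots$ in order of nondecreasing size, and put $\cX_j=\cU_{W_0}\cup\cdots\cup\cU_{W_j}$. The last of these open sets is $\Sect^{\geq m}(X)$. For $W=W_j$ with $j\geq 1$, the intersection $\cX_{j-1}\cap\cU_W$ is the part of $\cU_W$ lying over the complement $\St_W^\circ$ of the apex.

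By $(*)$, scanning is $r$-bijective over $\cX_0$. By excision and Lemma \ref{lem:local}, the map
\[H_*(s^{-1}\cX_j,s^{-1}\cX_{j-1})\to H_*(\cX_j,\cX_{j-1})\]
is induced by the product of the pair $(\St_W,\St_W^\circ)$ with an $r$-bijective map. Since $H_0(\St_W,\St_W^\circ)=0$, it is an isomorphism in degrees at most $r+1$. By induction and the five lemma, scanning is $r$-bijective over every $\cX_j$.

If $X$ is a graph, then scanning is a weak equivalence over $\cU_W$ and over $\cX_{j-1}\cap\cU_W$. By induction, it is a weak equivalence over the union $\cX_j$ of the open sets $\cX_{j-1}$ and $\cU_W$.
\end{proof}

\subsection{Graphs}
Edge stabilization replaces the particles on a closed interval by the midpoints of the segments into which they divide it, degenerate segments included \cite{ADK20}. We subdivide $\graf$ to make it simplicial and perform this operation on the middle third of the edge, which does not affect its homotopy class.

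\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Identify each $T_e$ with $\R/\Z$. A section consists of a point $y$ of $T=\prod_vT_v$ together with a path in $T_e$, for each edge $e=vv'$, joining the collapses of $y_v$ and $y_{v'}$. Let $\rho:T\to(\R/\Z)^E$ record the differences of these endpoints, and let $K\to T$ be the pullback along $\rho$ of the universal cover. Replacing each path by its homotopy class defines a fibration $\Sect(\graf)\to K$ with contractible fibers.

The outward directions at the two ends of an edge are opposite. Hence, with suitable orientations, $\rho$ induces the homomorphism that defines $G_\graf$. Its image is spanned by the differences of adjacent edges, so its cokernel is $\Z$. Since $T$ is aspherical, $K\simeq\Z\times K(G_\graf,1)$.

The space $\Sect^{\geq0}(\graf)$ is the preimage of an open set $K^+\subseteq K$, and $s:B(\graf)\to K^+$ is a weak equivalence by Theorem \ref{thm:main}. The path $s(c,\epsilon)_e$ is the pointwise sum of the scans of the individual particles. A particle in the middle third of $e$ is invisible from the vertices, and it contributes a loop that represents a fixed generator of $\pi_1(T_e)$. Therefore, writing $\delta_e$ for the corresponding deck transformation, we have
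\[s(e\cdot c,\epsilon)=\delta_e\,s(c,\epsilon)\quad\text{in }K\]
for all small $\epsilon$. In particular, $\delta_eK^+\subseteq K^+$. With $\delta=\prod_e\delta_e$, it follows that $B(\graf)[E^{-1}]$ is weakly equivalent to the increasing union $\bigcup_{j\geq0}\delta^{-j}K^+$.

It remains to show that this union is $K$. The points of $T$ occupying a given set of nodes form a contractible subspace, so $\Z^E$ permutes the components of its preimage in $K$ transitively. At least one of these components lies in $K^+$, and hence a large power of $\delta$ carries any of them into $K^+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:injective}]
For the first claim, we need only the known fact that each edge $e$ acts injectively on $H_*(B(\graf))$ \cite{ADK19}. We recall the reason. This module is computed by the reduced \'{S}wi\k{a}tkowski complex, a complex of free $\Z[E]$-modules whose differential has entries in the subring $\Lambda$ generated by differences of edges \cite[\S2.1]{ADK22}. Since $\Z[E]=\Lambda[e]$, the homology has the form $M\otimes\Z[e]$.

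For the second claim, the space $B_3$ of the theta graph with four edges is homotopy equivalent to a closed surface of genus $3$ (see \cite{CL} and \cite[\S1.2]{ADK22}). Every homomorphism from its fundamental group to a free group has nontrivial kernel, and finitely many nontrivial normal subgroups of this group intersect nontrivially. Thus, it embeds in no finite product of free groups.
\end{proof}

\begin{remark}\label{rem:formula}
Let $W$ be a set of vertices, each adjacent to at least two of the $\Delta$ components of $\graf\setminus W$. Assigning a nonzero complex number to each component, and so to each edge, gives a character $\chi$ of $\prod_vF_v$ that is trivial on $G_\graf$. These characters form a torus of dimension $\Delta-1$. A generic one is nontrivial on $F_v$ exactly when $v\in W$, so the K\"unneth theorem gives
\[\dim H_{|W|}\Big(\prod_vF_v;\mathbb{C}_\chi\Big)=\prod_{w\in W}(d(w)-2).\]
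These are the exponent and the product appearing in \cite[Thm. 1.1]{ADK22}.
\end{remark}

\section{Diagonals and stability}\label{section:stability}

We turn to Theorem \ref{thm:stability}. After subdividing, we may assume that $P$ consists of vertices. Until the last paragraph of this section, we also assume that $Y$ contains no nodes.

\subsection{Ordered configurations}
Write $\Conf_I(Y)$ for the space of injections of the finite set $I$ into $Y$. We may move the ray defining the stabilization into the interior of a maximal simplex. New particles are then added in a connected manifold of dimension at least $2$, so their positions do not matter up to homotopy. As in \cite[\S6.4]{CEF}, adding and forgetting particles make $I\mapsto H_q(\Conf_I(Y))$ a functor on finite sets and partial injections. By the classification of such functors \cite[Thm. 4.1.5]{CEF}, there is a decomposition
\begin{equation}\label{eq:decomposition}
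H_q(\Conf_I(Y))\cong\bigoplus_{J\subseteq I}M_q(J),
\end{equation}
natural for bijections, in which adding and forgetting particles are the evident inclusions and projections. The key estimate is the following.

\begin{lemma}\label{lem:degree}
If $|I|>2q$, then $M_q(I)=0$.
\end{lemma}

The singularities enter only through the next lemma, in which $\Delta$ denotes the small diagonal.

\begin{lemma}\label{lem:diagonal}
For $a\geq2$, the group $H_i(Y^a,Y^a\setminus\Delta)$ vanishes for $i<2(a-1)$.
\end{lemma}
\begin{proof}
Filter $\Delta\cong Y$ by skeleta. By excision, it suffices to treat the pairs $(\st(\sigma)^a,\st(\sigma)^a\setminus\Delta(\mathring\sigma))$, where $\mathring\sigma$ is an open simplex of $Y$. If $\dim\sigma=j$, the homology of this pair is the reduced homology of
\[S^{j(a-1)}\wedge(\Sigma L_\sigma)^{\wedge a}\cong T_\sigma^{\wedge(a-1)}\wedge\Sigma L_\sigma.\]
By Section \ref{section:stars}, the reduced homology of $T_\sigma$ vanishes below degree $2$.
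\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:degree}]
Let $\Xi$ be the total homotopy fiber of the cube of chain complexes $J\mapsto C_*(\Conf_J(Y))$, $J\subseteq I$, whose maps forget particles. By \eqref{eq:decomposition}, the spectral sequence of this cube collapses, and $H_q(\Xi)\cong M_q(I)$.

For a simple graph $G$ with vertex set $J$, let $\Delta_G\subseteq Y^J$ be the set of tuples in which adjacent vertices have equal coordinates. Let $\cG(J)$ be the total complex of the complexes $C_*(Y^J,Y^J\setminus\Delta_G)$, each shifted down by the number of edges of $G$, with the differential that adds an edge. The space $\Conf_J(Y)$ is the intersection of the open sets $\{y_\alpha\neq y_\beta\}$, and $Y^J\setminus\Delta_G$ is the union of those indexed by edges of $G$. By Mayer--Vietoris, $C_*(\Conf_J(Y))\to\cG(J)$ is a quasi-isomorphism. Forgetting the particle $\alpha$ extends to the map $\cG(J)\to\cG(J\setminus\{\alpha\})$ that is induced by projection on the summands in which $\alpha$ is isolated and is zero on the others.

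Thus, $\Xi$ has a model with summands indexed by pairs $(J,G)$. Regard $G$ as a graph on $I$ by adding isolated vertices, and filter by its number of components. The associated graded complex is a sum over partitions of $I$. By the Eilenberg--Zilber theorem, each summand is quasi-isomorphic to a tensor product with one factor for each part of the partition.

A singleton contributes the homotopy fiber of $C_*(Y)\to\Z$, whose homology begins in degree at least $1$. A part of size $a\geq2$ contributes the tensor product of $C_*(Y^a,Y^a\setminus\Delta)$ with the complex of connected graphs on $a$ vertices. The homology of the latter is free and concentrated at graphs with $a-1$ edges \cite{Vassiliev}, that is, in degree $1-a$. By Lemma \ref{lem:diagonal}, the homology of this factor begins in degree at least $a-1\geq a/2$. Summing over the parts, $H_q(\Xi)=0$ for $q<|I|/2$.
\end{proof}

\subsection{Unordered configurations}

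\begin{proof}[Proof of Theorem \ref{thm:stability}]
By Lemma \ref{lem:injective}, it is enough to prove surjectivity. The covering of $B_k(Y)$ by the ordered configuration space gives a spectral sequence converging to $H_*(B_k(Y))$. By \eqref{eq:decomposition}, Lemma \ref{lem:degree}, and Shapiro's lemma, its second page is
\[E^2_{p,q}=\bigoplus_{j\leq\min(k,2q)}H_p\big(\Sigma_j\times\Sigma_{k-j};M_q(\{1,\ldots,j\})\big),\]
where $\Sigma_{k-j}$ acts trivially. Stabilization acts through the inclusions $\Sigma_{k-j}\subseteq\Sigma_{k+1-j}$.

Suppose that $2(p+q)\leq k$. Then the sums for $k$ and $k+1$ have the same index set, and $2p\leq k-j$ in every summand. Nakaoka's theorem \cite{Nakaoka} states that $H_a(\Sigma_n)\to H_a(\Sigma_{n+1})$ is an isomorphism for $2a\leq n$. By the K\"unneth theorem, stabilization is therefore an isomorphism on $E^2$ in total degrees at most $k/2$. It follows that it is surjective on the abutment in these degrees.

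Finally, we allow nodes and induct on the number of them lying in $Y$. The case $k=0$ is clear, so let $k\geq1$. Let $z\in Y$ be a node, and choose $N$ as in Corollary \ref{cor:excision}, away from the support of $e$. By induction, the theorem holds for $Y\setminus\{z\}\cong Y\setminus N$. Since $H_0(N,\partial N)=0$, the map
\[e:H_i(B_k(Y),B_k(Y\setminus\{z\}))\to H_i(B_{k+1}(Y),B_{k+1}(Y\setminus\{z\}))\]
is an isomorphism for $2(i-1)\leq k-1$. The four lemma gives surjectivity onto $H_i(B_{k+1}(Y))$ for $2i\leq k$.
\end{proof}

\section{Group completion}\label{section:completion}

Throughout this section, $X$ and $P$ are as in Proposition \ref{prop:completion}.

\subsection{Vanishing particles}
For a locally compact polyhedron $O$, let $\Phi(O)$ be the space of finite subsets of $O$ in which particles may vanish at infinity. Precisely, $\Phi_n(O)$ is the subspace of the $n$th symmetric power of $O\cup\{\infty\}$ in which only $\infty$ may be repeated, and $\Phi(O)$ is the colimit over $n$. Configurations pull back continuously along families of open embeddings. Note that $T_\sigma=\Phi_1(\st(\sigma))$.

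\begin{lemma}\label{lem:cone}
Let $O\subseteq\st(\sigma)$ be an open neighborhood of the barycenter $\hat\sigma$ that is preserved by every $\phi_{\hat\sigma,\epsilon}$. Both maps $T_\sigma\to\Phi(\st(\sigma))\to\Phi(O)$ are weak equivalences.
\end{lemma}
\begin{proof}
Given a compact family in $\Phi(\st(\sigma))$, a sufficiently small window at $\hat\sigma$ contains at most one particle of each member. Pulling back along $\phi_{\hat\sigma,\epsilon}$ therefore deforms the family into $T_\sigma$, and this deformation preserves $T_\sigma$. For small $\epsilon$, the map $\phi_{\hat\sigma,\epsilon}$ sends $\st(\sigma)$ into $O$, and pullback along it is a homotopy inverse to the second map.
\end{proof}

Let $\cS$ be defined in the same way as $\Sect(X,P)$, with $\Phi(\st(\sigma))$ in place of $T_\sigma$. By Lemma \ref{lem:cone}, the inclusion $\Sect(X,P)\to\cS$ is a weak equivalence. The advantage of $\cS$ is that it allows us to scan at a fixed scale.

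\subsection{A flow}
We use the coordinates $u_v=t_v/\max_wt_w$. They identify $X$ with the set of tuples in $[0,1]$ that have maximum $1$ and are supported on a simplex. For $0<a<1$, let $D(a)$ be the union over maximal simplices $\tau$ of the sets
\[\{x: u_v(x)\geq a\text{ for all vertices }v\in\tau\}.\]
These sets are disjoint convex closed balls around the barycenters. Put $D=D(\frac13)$. For a vertex $z\in P$, put $C_z=\{x:u_v(x)<\frac1{10}\text{ for all }v\neq z\}$. Let $X'$ be the complement of the $C_z$ and of the interior of $D(\frac9{10})$. The inclusion $B(X')\to B(X\setminus P)$ is a homotopy equivalence.

Let $Q$ be the poset of nonmaximal simplices, and let $\kappa(x)$ be the simplex spanned by the vertices $v$ with $u_v(x)>\frac23$. If $x\notin D$, then $\kappa(x)\in Q$. For an upward closed subset $A\subseteq Q$, we have the open subset
\[O_A=\{x\in X'\setminus D:\kappa(x)\in A\}\]
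of $X'$. In particular, $O_Q=X'\setminus D$.

Choose a flow $\gamma_t$ on $[0,1]$ that fixes $[0,\frac15]\cup\{\frac12\}\cup[\frac45,1]$ and moves all other points toward $\frac12$. Applying it to every coordinate $u_v$ gives a flow $g_t$ on $X'$. For $t>0$, the map $g_t$ carries $D$ into its interior, and $\kappa(y)\subseteq\kappa(x)$ for all $y$ near $g_t(x)$. Hence $g_t$ carries $X'\setminus O_A$ into its interior. It follows that, for $t\geq 0$, the maps $g_t$ act on the spaces $\Phi(O_A)$, compatibly with restriction.

Let $U_n\subseteq\Phi_n(O_A)$ consist of the configurations with fewer than $n$ particles outside $g_1^{-1}(\inte(X'\setminus O_A))$. It is an open neighborhood of $\Phi_{n-1}(O_A)$, and
\begin{equation}\label{eq:flow}
g_t(U_n)\subseteq U_n,\qquad g_t(\Phi_{n-1}(O_A))\subseteq\Phi_{n-1}(O_A),\qquad g_1(U_n)\subseteq\Phi_{n-1}(O_A).
\end{equation}

\begin{lemma}\label{lem:quasifibration}
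Let $\sigma$ be a minimal element of an upward closed set $A\subseteq Q$, and put $A'=A\setminus\{\sigma\}$. The restriction $\Phi(O_A)\to\Phi(O_{A'})$ is a quasifibration with fiber $\Phi(R)$, where $R=\{x\in X'\setminus D:\kappa(x)=\sigma\}$.
\end{lemma}
\begin{proof}
Over $\Phi_n(O_{A'})\setminus\Phi_{n-1}(O_{A'})$, the map is a product with fiber $\Phi(R)$. The deformation \eqref{eq:flow} of the base is covered by a deformation of the total space. In this situation, the Dold--Thom criterion \cite[Lem. 7.2]{May} asserts that the map is a quasifibration provided $g_1$ induces homotopy equivalences between fibers.

The map on the fiber over $b$ is
\[c\mapsto(g_1(c)\cap R)\cup c_0,\qquad\text{where } c_0=g_1(b)\cap R.\]
Let $R'$ be the set of $y\in R$ such that $u_w(y)>\gamma_1(\frac23)$ for some vertex $w\notin\sigma$. Then $g_1(R)$ misses $R'$. On the other hand, $c_0\subseteq R'$, since a point $x\in O_{A'}$ with $g_1(x)\in R$ satisfies $\kappa(x)\supsetneq\sigma$.

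Every $y\in R'$ can be moved to infinity within $R'$. Indeed, choose a maximal simplex $\tau$ containing $y$, and replace $u_v$ by $\max(u_v,t/3)$ for $v\in\tau$. This path stays in $R'$ for $0\leq t<1$ and reaches $D$ at $t=1$. Take such a path starting at a particle of $c_0$, and move the last particle of $c_0$ on the path along the remainder of it. By repeating this, we deform $c_0$ to the empty configuration within $R'$.

The map on fibers is thus homotopic to $c\mapsto g_1(c)\cap R$, which $g_t$ deforms to the identity.
\end{proof}

\subsection{Scanning away from the balls}
Let $\cS_Q$ be the space of compatible families $(f_\sigma:\sigma\to\Phi(\st(\sigma)))_{\sigma\in Q}$ that are empty at the vertices in $P$. The restriction $\cS\to\cS_Q$ is a fibration. Fix $\epsilon>0$ so small that the windows at points of $P$ miss $X'$ and the windows at points of nonmaximal simplices miss $D$. Scanning at scale $\epsilon$ gives a commutative square
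\begin{equation}\label{eq:square}
\begin{array}{ccc}
B(X')&\longrightarrow&\cS\\
\downarrow&&\downarrow\\
\Phi(O_Q)&\longrightarrow&\cS_Q.
\end{array}
\end{equation}
Shrinking the scale shows that the top map is homotopic to our original scanning map.

\begin{lemma}\label{lem:flexible}
The bottom map in \eqref{eq:square} is a weak equivalence.
\end{lemma}
\begin{proof}
Write $O_{\geq\sigma}$ for $O_{Q_{\geq\sigma}}$. We first show, by induction on $|A|$, that restriction induces a weak equivalence
\begin{equation}\label{eq:holim}
\Phi(O_A)\to\holim_{\sigma\in A}\Phi(O_{\geq\sigma})
\end{equation}
for every upward closed $A\subseteq Q$. This is clear if $A$ is empty or has a least element. Otherwise, choose $\sigma\in A$ minimal and consider the square
\[\begin{array}{ccc}
\Phi(O_A)&\longrightarrow&\Phi(O_{Q_{\geq\sigma}})\\
\downarrow&&\downarrow\\
\Phi(O_{A\setminus\{\sigma\}})&\longrightarrow&\Phi(O_{Q_{>\sigma}}).
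\end{array}\]
By Lemma \ref{lem:quasifibration}, the vertical maps are quasifibrations with the same fiber, so the square is homotopy cartesian. So is the corresponding square of homotopy limits, since the nerve of $A$ is the union of the nerves of $A\setminus\{\sigma\}$ and $Q_{\geq\sigma}$ along that of $Q_{>\sigma}$. These three posets are smaller than $A$, which completes the induction.

We now compare \eqref{eq:holim} with scanning. For $\sigma\in Q$, put
\[N_\sigma=\{x\in X\setminus D:\kappa(x)\supseteq\sigma\}.\]
We claim that
\begin{equation}\label{eq:avoid}
\phi_{x,\eta}(N_\sigma)\cap D=\varnothing\qquad\text{for all $x\in\sigma$ and $0<\eta\leq1$.}
\end{equation}
To see this, let $y\in N_\sigma$ lie in the maximal simplex $\tau$. Some vertex $w\in\tau$ has $u_w(y)<\frac13$, and necessarily $w\notin\sigma$. The map $\phi_{x,\eta}$ multiplies $t_w$ by $\eta$, and it multiplies the largest coordinate by at least $\eta$. Hence it does not increase $u_w$, which proves the claim.

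The condition $\kappa\supseteq\sigma$ is convex in each simplex and holds at $\hat\sigma$. Together with \eqref{eq:avoid}, this shows that Lemma \ref{lem:cone} applies to $N_\sigma$. Now $O_{\geq\sigma}=N_\sigma$ unless $\sigma$ is a vertex $z\in P$. In that case $O_{\geq z}=N_z\setminus C_z$, and pulling back along $\phi_{z,\eta}$ contracts $\Phi(O_{\geq z})$ to the empty configuration.

The nerve of $Q_{\leq\sigma}$ is $\sigma$ itself. Thus, $\cS_Q$ is the homotopy limit over $Q$ of the diagram whose value is a point at the vertices in $P$ and $\Phi(\st(\sigma))$ elsewhere. By the preceding paragraph, restriction is a weak equivalence
\[\cS_Q\to\holim_{\sigma\in Q}\Phi(O_{\geq\sigma}).\]
Its composite with scanning sends $c$ to the family $x\mapsto\phi_{x,\epsilon}^{-1}(c)\cap N_\sigma$. By \eqref{eq:avoid}, this formula remains continuous on $\Phi(O_Q)$ as $\epsilon$ increases to $1$. Its value at a vertex $z\in P$ continues to miss $C_z$, because $\phi_{z,\eta}(C_z)\subseteq C_z$. At $\epsilon=1$, we obtain the weak equivalence \eqref{eq:holim} for $A=Q$.
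\end{proof}

\subsection{Restoring the balls}
The last input is the manifold case, which we need only for a punctured open ball $M\subseteq\R^n$ with $n\geq2$. McDuff's theorem \cite[Thm. 1.2]{McDuff} asserts that the scanning map $B(M)\to\mathrm{Map}_c(M,S^n)$ induces an isomorphism on homology after stabilization is inverted. On the target, stabilization inserts the scan of one particle near the puncture.

\begin{proof}[Proof of Proposition \ref{prop:completion}]
We first make stabilization act on the square \eqref{eq:square}. Let $p$ be the barycenter of the maximal simplex $\tau$. Choose closed balls $C\subseteq\inte C'$ around $p$ in the interior of $D(\frac9{10})$, and a point $q\neq p$ in $\inte C$. Let $\nu:\tau\to\tau$ be a radial map that collapses $C$ to $p$, is injective elsewhere, and is the identity outside $C'$. Taking $\epsilon$ small, define $e_p:\cS\to\cS$ by replacing $f_\tau$ with $f_\tau\circ\nu$ outside $C$ and with the scan of $\{q\}$ inside $C$.

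This is a map over $\cS_Q$, and it identifies $\cS$ with the subspace of sections having prescribed values on $C$. Since the space of based maps out of $(C,p)$ is contractible, $e_p$ is a weak equivalence on each fiber over $\cS_Q$.

For $c\in B(X')$, we have $e_p(s(c))=s(c\cup\{q\})$. A radial isotopy supported in $D(\frac45)$ pushes $c\cup\{q\}$ out into $X'$, and the result is the stabilization of $c$ at $p$. Scanning this isotopy gives a homotopy $e_p\circ s\simeq s\circ e_p$ over $\cS_Q$. Let $e$ be the composite of the $e_p$.

Let $\cS'\to\Phi(O_Q)$ be the pullback of the fibration $\cS\to\cS_Q$. By Lemma \ref{lem:flexible}, $\cS'\to\cS$ is a weak equivalence. Scanning and the homotopy above give a map of mapping telescopes
\[\mathrm{Tel}(B(X'),e)\to\mathrm{Tel}(\cS',e)\]
over $\Phi(O_Q)$. Over any subspace of the base, the target is weakly equivalent to the corresponding part of $\cS'$. Call a subspace of $\Phi(O_Q)$ \emph{good} if the map of telescopes is a homology equivalence over it. We must show that $\Phi(O_Q)$ is good.

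\emph{Every point $b$ is good.} The fiber of $B(X')$ over $b$ is $B(D\cap X')$, which is equivalent to its subspace $B(D(\frac23)\cap X')$. We may assume that $\epsilon$ is so small that, for $c$ in this subspace, $s(b\cup c)$ agrees with $s(c)$ on $D(\frac12)$ and with $s(b)$ outside the interior of $D(\frac12)$. The complement of this interior in each maximal simplex is a collar of the boundary. Hence the fiber of $\cS'$ is equivalent to its subspace of sections that agree with $s(b)$ on these collars. On these subspaces, the map of fibers is the product of the classical scanning maps of the punctured balls, one for each maximal simplex, where Lemma \ref{lem:cone} identifies $\Phi(\st(\tau))$ with a sphere. McDuff's theorem now shows that $b$ is good.

\emph{Each $\Phi_n=\Phi_n(O_Q)$ is good.} We use induction on $n$, the space $\Phi_0$ being a point. Over $\Phi_n\setminus\Phi_{n-1}$, the space $B(X')$ is a product, so every subspace of $\Phi_n\setminus\Phi_{n-1}$ is good by the Serre spectral sequence. By \eqref{eq:flow}, the inclusion $\Phi_{n-1}\subseteq U_n$ is a homotopy equivalence. The same is true of the inclusion of preimages in $B(X')$, because $g_t$ acts on $B(X')$, and in $\cS'$, because $\cS'$ is a fibration. Thus $U_n$ is good. The Mayer--Vietoris sequence for the open cover $\{U_n,\Phi_n\setminus\Phi_{n-1}\}$ shows that $\Phi_n$ is good.

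Every compact subset of $\Phi(O_Q)$ lies in some $\Phi_n$, so $\Phi(O_Q)$ is good.
\end{proof}

\end{document}
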